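\documentclass[12pt]{amsart}
\usepackage{amsthm, amssymb}
\theoremstyle{plain} \numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}

\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\HH{\mathbb H}
\def\G{\Gamma}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{Hyperbolic manifolds which do not bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 57R75; Secondary 57R85, 22E40, 57S12}
\keywords{hyperbolic manifold, cobordism, Stiefel--Whitney number, real Bott manifold.}

\begin{abstract}
J.~G.~Chen found closed hyperbolic manifolds which are not boundaries in all dimensions $n\ge 4$ with $n\not\equiv 3\pmod 4$. We settle the remaining dimensions: such a manifold exists for every $n\ge 2$ other than $3$. We also show that it can be chosen orientable when $n=9$, $n=11$ or $n\ge 13$. Apart from $5$ and $10$, which we leave open, these are the only dimensions in which orientable examples can exist. Both results follow from the fact that every linear $\R P^2$ or $\R P^3$ bundle over a real Bott manifold, defined by a sum of line bundles, is cobordant to a disjoint union of arithmetic hyperbolic manifolds.
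\end{abstract}

\maketitle

\section{Introduction}

A {\it hyperbolic manifold} will mean a closed connected riemannian manifold of constant curvature $-1$. A closed manifold {\it bounds} if it is the boundary of a compact smooth manifold, orientable or not. By Thom \cite{thom54} this happens exactly when all its Stiefel--Whitney numbers vanish.

Every closed flat manifold bounds \cite{ha-ro82}. In contrast, every cobordism class of dimension at least two contains manifolds with curvature arbitrarily close to $-1$ \cite{onta20}. Hyperbolic manifolds are harder to place. Their Pontrjagin numbers vanish, and the usual way to obtain them, passing to a deep finite cover of an arithmetic orbifold, gives no control over numbers modulo $2$. Chen \cite{chen25} proved that non-bounding hyperbolic $n$-manifolds exist whenever $n\ge 4$ and $n\not\equiv 3\pmod 4$. He left the dimensions $4m+3$ open, outlining a possible approach to those not of the form $2^j-1$. Our first theorem completes the answer.

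\begin{theo} \label{main}
For every $n\ge 2$ with $n\ne 3$ there is an arithmetic hyperbolic $n$-manifold which does not bound. If $n+1$ is not a power of $2$, it can be chosen to be a polynomial generator of the unoriented cobordism ring.
\end{theo}

The exception is necessary since all closed $3$-manifolds bound. Our second theorem treats the orientable case.

\begin{theo} \label{main1}
If $n=9$, $n=11$ or $n\ge 13$, then there is an orientable arithmetic hyperbolic $n$-manifold which does not bound.
\end{theo}

An oriented hyperbolic manifold represents a torsion element of the oriented cobordism group $\Omega_n$, and $\Omega_n$ has no torsion for $n=2,3,4,6,7,8,12$, see \cite{wall60}. Hence we have the following.

\begin{coro}
Let $n\ge 2$ and $n\ne 5,10$. All orientable hyperbolic $n$-manifolds bound if and only if $n\in\{2,3,4,6,7,8,12\}$.
\end{coro}

We do not decide the orientable case in dimensions $5$ and $10$.

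Both theorems rest on the following realization result.

\begin{theo} \label{real}
Let $L_0,\dots,L_k$ be real line bundles over a real Bott manifold of dimension $d$, where $k=2$ or $3$. Then the projective bundle $E=P(L_0\oplus\dots\oplus L_k)$ is unoriented cobordant to a disjoint union of $2^d$ arithmetic hyperbolic manifolds. If $k=3$ and $E$ is orientable, then these can all be chosen orientable.
\end{theo}

The idea of changing a cobordism class by regluing along a totally geodesic hypersurface with an involution, and of following the change on fixed point sets, is Chen's \cite{chen25}. He obtains the hypersurface from the embedding theorem of Kolpakov, Reid and Slavich \cite{k-r-s18}, and our Lemma~\ref{embed} is an equivariant form of that theorem, proved by similar means. What we add is to carry an action of $(\Z/2)^n$ through the induction on the dimension $n$. Any element of the group is then available for the next regluing, and this freedom produces all real Bott manifolds as base spaces. Orientability comes from starting with the right-angled dodecahedron.

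Section~\ref{sect:bott} expresses the bundles $E$ as iterated mapping tori. Section~\ref{sect:hyp} imitates a mapping torus by two hyperbolic manifolds and deduces Theorem~\ref{real}. It then remains to find bundles which do not bound. We do so for the fiber $\R P^3$ in Section~\ref{sect:three}, proving Theorem~\ref{main1}, and for the fiber $\R P^2$ in Section~\ref{sect:two}, proving Theorem~\ref{main}. Cohomology has $\Z/2$ coefficients throughout.

\section{Real Bott manifolds and mapping tori} \label{sect:bott}

We first recall real Bott manifolds in the form given in \cite{ka-ma09} and \cite[Section 2]{masu08}. Let $A=(A^i_j)$ be a strictly upper triangular $(0,1)$ matrix of size $d$. Let $a_i$ be the involution of $T^d\subset\mathbb C^d$ which sends $z_i$ to $-z_i$, conjugates the coordinates $z_j$ with $A^i_j=1$, and fixes the other coordinates. The $a_i$ generate a free action of $(\Z/2)^d$, whose quotient $B(A)$ is a {\it real Bott manifold}. Its cohomology ring is
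\[
H^*(B(A))=\Z/2[x_1,\dots,x_d]/(x_j^2+\alpha_jx_j),\qquad \alpha_j=\sum_iA^i_jx_i,
\]
where $x_1,\dots,x_d$ correspond to the characters dual to $a_1,\dots,a_d$. In particular every real line bundle over $B(A)$ comes from a character of $(\Z/2)^d$. The tangent bundle is a sum of line bundles with first Stiefel--Whitney classes $\alpha_1,\dots,\alpha_d$.

Let $G$ be an elementary abelian $2$-group. For a closed $G$-manifold $F$ with finitely many fixed points, we write $\delta(F)$ for the formal sum, with coefficients in $\Z/2$, of the isomorphism classes of the tangent representations at the fixed points. The fixed point set is automatically finite if $F$ is connected, the action is effective and the rank of $G$ equals $\dim F$. This will be the case for all our actions, up to disjoint union.

\begin{lemm} \label{CF}
If $\delta(F)=\delta(F')$ and $\dim F=\dim F'>0$, then $F$ and $F'$ are cobordant.
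\end{lemm}

\begin{proof}
Pair off the fixed points of $F\sqcup F'$ so that paired points have isomorphic tangent representations, and attach an equivariant $1$-handle at each pair. We obtain a cobordant $G$-manifold without fixed points. Such a manifold bounds by Conner and Floyd \cite[Theorem 30.1]{co-fl64}.
\end{proof}

Let $r$ be a new generator of order $2$. For $\tau\in G$ the mapping torus
\[
T_\tau F=(F\times S^1)/\big((p,z)\sim(\tau p,-z)\big)
\]
has an action of $G\times\langle r\rangle$, where $G$ acts on $F$ and $r$ conjugates $z$. For a representation $V$ of $G$, let $V_\tau$ be $V\oplus\R$ with $G$ acting trivially on $\R$ and $r(v,t)=(\tau v,-t)$. Let $\gamma_\tau$ be the linear map on formal sums given by $V\mapsto V_1+V_\tau$. The fixed points of $T_\tau F$ are the points $[p,1]$ and $[p,\sqrt{-1}]$ with $p\in F^G$, and so
\begin{equation} \label{torus}
\delta(T_\tau F)=\gamma_\tau\delta(F).
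\end{equation}

The group $G_k=\{\pm1\}^{k+1}/\{\pm1\}$ acts on $\R P^k$ by changing signs of coordinates.

\begin{lemm} \label{iter}
The manifold $E$ of Theorem~\ref{real} is diffeomorphic to an iterated mapping torus $T_{\tau_1}\cdots T_{\tau_d}\R P^k$ with $\tau_i\in G_k\times\langle r_d,\dots,r_{i+1}\rangle$, where $r_j$ is the generator added by $T_{\tau_j}$. If $k=3$ and $E$ is orientable, then each $\tau_i$ is a product of an even number of elements taken from the coordinate reflections in $G_3$ and the $r_j$.
\end{lemm}

\begin{proof}
Let $L_j$ come from the character $\lambda_j$ and put $u_i=\diag(\lambda_0(a_i),\dots,\lambda_k(a_i))\in G_k$. Then $E$ is the quotient of $\R P^k\times T^d$ by the commuting involutions $(u_i,a_i)$. Dividing by them in the order $i=d,\dots,1$ gives the first assertion, with $\tau_i=u_i\prod_{j>i}r_j^{A^i_j}$. If $k=3$ and $E$ is orientable, each $(u_i,a_i)$ preserves the orientation of $\R P^3\times T^d$. This is the second assertion.
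\end{proof}

Finally we record how to integrate over the fibers of $p\colon E\to B(A)$. Put $t_i=w_1(L_i)$ and let $h$ be the class of the tautological line bundle. The tangent bundle along the fibers is stably a sum of line bundles with classes $h+t_i$, and for a polynomial $g$ we have
\begin{equation} \label{push}
p_*g(h)=\text{the coefficient of $h^{-1}$ in }\frac{g(h)}{\prod_i(h+t_i)},
\end{equation}
the fraction being expanded in descending powers of $h$. When the $t_i$ are treated as elements of a field, this coefficient is the sum of the residues at the finite poles.

\section{Hyperbolic manifolds with symmetry} \label{sect:hyp}

This section is devoted to Theorem~\ref{real}. Let $\phi=(1+\sqrt5)/2$, and realize hyperbolic space $\HH^n$ by means of the quadratic form
\[
-\phi\,\xi_0^2+\xi_1^2+\dots+\xi_n^2.
\]
Let $\G_n$ be the group of isometries of $\HH^n$ given by matrices over $\Z[\phi]$. The Galois conjugate form is positive definite, so $\G_n$ is a cocompact arithmetic lattice of simplest type.

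\begin{defi}
A $G$-manifold is {\it admissible} if it is equivariantly isometric to $\HH^n/\ker\chi$, where $\Delta$ is a subgroup of finite index in $\G_n$ and $\chi\colon\Delta\to G$ is an epimorphism with torsion-free kernel.
\end{defi}

Our starting points are two small covers in the sense of \cite{da-ja91}.

\begin{lemm} \label{seed}
For $k=2,3$ there is an admissible $G_k$-manifold $N_k$ of dimension $k$ with $\delta(N_k)=\delta(\R P^k)$. Moreover $N_3$ is orientable, and the coordinate reflections in $G_3$ reverse its orientation.
\end{lemm}

\begin{proof}
Let $\epsilon_0,\dots,\epsilon_k$ be the standard basis. The reflections in the vectors
\[
\phi^{-1}\epsilon_0-\phi\epsilon_1,\quad \epsilon_1-\epsilon_2,\quad\dots,\quad \epsilon_{k-1}-\epsilon_k,\quad \epsilon_k,
\]
which have norms $2,\dots,2,1$, lie in $\G_k$. They generate the Coxeter group $[5,4]$ if $k=2$ and $[5,3,4]$ if $k=3$. Thus $\G_k$ contains, with finite index, the reflection group $\Delta$ of the regular right-angled pentagon or dodecahedron.

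Color the facets with $0,\dots,k$ so that adjacent facets have different colors. Let $\chi$ send the reflection in a facet of color $i$ to the $i$-th coordinate reflection in $G_k$. Any $k$ coordinate reflections form a basis of $G_k$. Hence $\chi$ maps each vertex stabilizer isomorphically onto $G_k$, and its kernel is torsion-free. The manifold $N_k=\HH^k/\ker\chi$ has one fixed point for each vertex. If the color missing at the vertex is $i$, then the tangent representation is that of $\R P^k$ at its $i$-th coordinate point. It suffices therefore to make each color missing at an odd number of vertices.

For the pentagon the coloring $0,1,0,1,2$ does this. For the dodecahedron take any $4$-coloring. The faces disjoint from a given face are the opposite face and its five neighbors, and no three of these are pairwise disjoint. So each color is used at most three times, hence exactly three times, and is missing at $20-15=5$ vertices. Finally, the determinant is well defined on $G_3$, and its composition with $\chi$ is the orientation character of $\Delta$.
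\end{proof}

We shall use two known properties of $\G_n$. By Bergeron, Haglund and Wise \cite{b-h-w11} it is virtually the fundamental group of a compact special cube complex. This has the following consequences.
\begin{enumerate}
\item[(S)] Every quasiconvex subgroup of $\G_n$ is closed in the profinite topology \cite{b-h-w11}, \cite{ha-wi08}.
\item[(G)] Every subgroup $\pi$ of finite index in $\G_n$ is good, that is, $\pi$ and its profinite completion $\hat\pi$ have the same cohomology with coefficients in any finite module \cite[Section 3]{mi-za16}.
\end{enumerate}
If $\pi$ in (G) is torsion-free, then $\hat\pi$ has finite cohomological dimension, so $\hat\pi$ is torsion-free as well.

\begin{lemm} \label{embed}
An admissible $G$-manifold $N$ of dimension $n\ge2$ is a totally geodesic hypersurface of an admissible $(G\times\langle r\rangle)$-manifold $M$. It has an invariant neighborhood $N\times(-1,1)$ on which $G$ acts through the first factor and $r(p,t)=(p,-t)$. If $N$ is orientable, then so is $M$.
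\end{lemm}

\begin{proof}
Write $N=\HH^n/\pi$ with $\Delta/\pi=G$. Identify $r$ with the reflection of $\HH^{n+1}$ in $\HH^n=\{\xi_{n+1}=0\}$, and put $\Sigma=\Delta\times\langle r\rangle\subset\G_{n+1}$. As $\Sigma$ acts cocompactly on $\HH^n$, all its subgroups of finite index are quasiconvex, and hence closed by (S). We claim that $\G_{n+1}$ has an orientation preserving normal subgroup $\Lambda$ of finite index such that
\begin{enumerate}
\item[(a)] $\Sigma\cap\pi\Lambda=\pi$,
\item[(b)] if $g\in\Sigma\Lambda$ and $g\HH^n$ meets $\HH^n$, then $g\in\Sigma$,
\item[(c)] $\pi\Lambda$ is torsion-free.
\end{enumerate}
Each condition persists when $\Lambda$ is made smaller, so we may arrange them separately.

Condition (a) can be arranged because $\pi$ is closed and has finite index in $\Sigma$. The elements $g\in\G_{n+1}$ such that $g\HH^n$ meets $\HH^n$ form finitely many double cosets $\Sigma g\Sigma$, by cocompactness. Since $\Sigma$ is closed, the group $\Sigma\Lambda$ avoids all of them except $\Sigma$ when $\Lambda$ is small. This gives (b).

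The argument for (a) applies to every subgroup of finite index in $\pi$. So the closure of $\pi$ in $\hat\G_{n+1}$ is isomorphic to $\hat\pi$, which is torsion-free. Let $g\ne1$ be an element of finite order in $\G_{n+1}$. If every $\pi\Lambda$ contained a conjugate of $g$, then by compactness a conjugate of $g$ in $\hat\G_{n+1}$ would lie in the closure of $\pi$. This is impossible as $\G_{n+1}$ is residually finite. There are only finitely many conjugacy classes of such $g$, so (c) can be arranged.

Put $M=\HH^{n+1}/\pi\Lambda$. By (a) we have $\Sigma\Lambda/\pi\Lambda\cong\Sigma/\pi=G\times\langle r\rangle$, so $M$ is admissible by (c). By (a) and (b), $N$ embeds in $M$. The action near $N$ is induced by that of $\Sigma$ near $\HH^n$, and so has the stated form. If $\pi$ preserves orientation, then so does $\pi\Lambda$.
\end{proof}

\begin{prop} \label{twist}
Let $N$ be an admissible $G$-manifold of dimension $n\ge2$ and let $\tau\in G$. There are admissible $(G\times\langle r\rangle)$-manifolds $M$ and $M'$ of dimension $n+1$ with
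\[
\delta(M)+\delta(M')=\gamma_\tau\delta(N).
\]
Suppose that $N$ is orientable and $\tau$ preserves its orientation. Then $M$ and $M'$ are orientable, $r$ reverses their orientations, and $G$ has the same orientation character on them as on $N$.
\end{prop}

\begin{proof}
Take $M$ from Lemma~\ref{embed} and cut it along $N$. The resulting manifold $M_0$ has totally geodesic boundary $N\times\{0^+,0^-\}$. Let $M'$ be obtained from $M_0$ by gluing $(p,0^+)$ to $(\tau p,0^-)$. It is a closed connected hyperbolic manifold. Since $\tau$ commutes with $G$ and $\tau^2=1$, the action of $G\times\langle r\rangle$ on $M_0$ descends to an effective isometric action on $M'$. The seam has a neighborhood $N\times(-1,1)$ on which $G$ acts through the first factor and $r(p,t)=(\tau p,-t)$.

In particular $r\tau$ is the reflection in the seam. It follows that $M$ and $M'$ have isometric quotient orbifolds: each is the quotient of $M_0$ with its boundary $N/G$ made into a mirror. So the lifts of $G\times\langle r\rangle$ to the universal cover of $M'$ form a group conjugate to $\Sigma\Lambda$, and $M'$ is admissible.

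The fixed points away from $N$ are the same in $M$ and $M'$, and cancel in $\delta(M)+\delta(M')$. A fixed point of $N$ with tangent representation $V$ contributes $V_1$ to $\delta(M)$ and $V_\tau$ to $\delta(M')$. This proves the formula. If $\tau$ preserves the orientation of $N$, an orientation of $M$ induces one of $M'$, and the orientation characters can be read off near $N$ in $M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{real}]
Let $\tau_1,\dots,\tau_d$ be as in Lemma~\ref{iter}. Start from $N_k$ and apply Proposition~\ref{twist} with $\tau_d,\dots,\tau_1$ in turn, each time to all the manifolds produced by the preceding step. We end with $2^d$ admissible manifolds $M_j$ such that
\[
\sum_j\delta(M_j)=\gamma_{\tau_1}\cdots\gamma_{\tau_d}\delta(\R P^k)=\delta(E),
\]
by Lemma~\ref{seed} and \eqref{torus}. Their union is cobordant to $E$ by Lemma~\ref{CF}.

Suppose that $k=3$ and $E$ is orientable. Inductively, the manifolds at each step are orientable, and the coordinate reflections and the $r_j$ reverse their orientations. By Lemma~\ref{iter} the next $\tau_i$ then preserves these orientations, and the induction continues.
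\end{proof}

\section{Orientable bundles with fiber $\R P^3$} \label{sect:three}

Let $B_d$ be the real Bott manifold with $A^i_j=1$ exactly when $j=i+1$. Thus $x_j^2=x_{j-1}x_j$, where $x_0=0$, and $w_1(B_d)=x_1+\dots+x_{d-1}$. The manifold $B_0$ is a point. On $B_d\times B_{d'}$ we write $x$ for the class $x_d$ of the first factor, $y$ for the class $x_{d'}$ of the second factor, and $w$ for $w_1(B_d\times B_{d'})$. Let $E_{d,d'}$ be the $\R P^3$ bundle over $B_d\times B_{d'}$ with
\begin{equation} \label{ts}
(t_0,t_1,t_2,t_3)=(w,\,x,\,y,\,x+y).
\end{equation}
It is orientable, because $w_1(E_{d,d'})=w+\sum_i(h+t_i)=0$. If a disjoint union does not bound, then one of its components does not. So Theorem~\ref{main1} follows from Theorem~\ref{real} and the next proposition, which we prove in this section.

\begin{prop} \label{nonb}
If $n=9$, $n=11$ or $n\ge13$, then some $E_{d,d'}$ with $d+d'+3=n$ does not bound.
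\end{prop}

We collect the relevant Stiefel--Whitney numbers in a genus. Let $R=\Z/2[q_1,q_2,\dots]$ and put
\[
\sigma(T)=\sum_{a\ge1}q_aT^a,\quad U(t)=t+\sigma(t^2),\quad Q(t)=\frac{U(t)}t,\quad e(t)=\frac{U(t)}{t^2}.
\]
Then $e'=t^{-2}$, so $Ue'=e$. Also $Q(t)^2=K(t^2)$, where
\[
K(T)=1+\sum_{a\ge1}q_a^2T^{2a-1}.
\]
We use $Q$ also for the multiplicative characteristic class defined by the series $Q(t)$, and set $\Phi(M)=Q(TM)[M]\in R$. This vanishes if $M$ bounds.

In what follows the subscripts $w,x,y$ denote partial derivatives, and $\Res$ is the coefficient of $x^{-1}$ in a Laurent series. Since we are in characteristic $2$, differentiating twice in the same variable gives zero, and squares have zero derivative. We first integrate over the base.

\begin{lemm} \label{chain}
For $f\in R[[w,x]]$ let $I_d(f)$ be the value of $Q(TB_d)f(w_1(B_d),x_d)$ on $[B_d]$. With $U=U(x)$ and $e=e(x)$,
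\[
I_d(f)=\begin{cases}
\Res\,\big(U^{-1}f(0,x)+Uf_{wx}(0,x)\big)e^d&\text{if $d$ is even,}\\
\Res\,\big(f_x(x,x)+Uf_{wx}(x,x)\big)e^d&\text{if $d$ is odd.}
\end{cases}
\]
\end{lemm}

\begin{proof}
For $d=0$ both sides are $f(0,0)$. Let $d\ge1$ and put $g(w,x)=f(w,x)+f(w,0)$, so that $g_x=f_x$. As $x_d^m=x_dx_{d-1}^{m-1}$, integration over the fibers of $B_d\to B_{d-1}$ gives
\[
I_d(f)=I_{d-1}(\tilde f),\qquad \tilde f(w,x)=e(x)\,g(w+x,x).
\]
With $g$ and its derivatives evaluated at $(w+x,x)$, we have
\[
U^{-1}\tilde f=e'g,\qquad \tilde f_x=e'g+eg_w+eg_x,\qquad U\tilde f_{wx}=eg_w+Ueg_{wx}.
\]

If $d$ is odd, induction shows that $I_d(f)$ is the residue of $(e'g+eg_w+Ueg_{wx})e^{d-1}$, where the argument of $g$ is $(x,x)$. Adding the derivative of $e^dg(x,x)$, which has no residue, we obtain the desired formula.

If $d$ is even, $I_d(f)$ is the residue of $(e'g+eg_x+Ueg_{wx})e^{d-1}$, where the argument of $g$ is $(0,x)$. The middle term is the derivative of $e^dg(0,x)$ and may be dropped. The first term is $U^{-1}ge^d$. In it we may replace $g$ by $f$, because they differ by the constant $f(0,0)$, and $e^{d-1}e'\,dx=u^{-d-1}du$ has no residue, $u=1/e$ being a local parameter.
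\end{proof}

Next we integrate over the fiber and combine the two results. Put $X=x^2$, $Y=y^2$, $Z=X+Y$ and
\[
c(S,T)=\sigma(S)+\sigma(T)+\sigma(S+T).
\]

\begin{lemm} \label{genus}
Let $k,l\ge0$.
\begin{enumerate}
\item[(1)] $\Phi(E_{2k+1,2l+1})$ is the coefficient of $X^kY^l$ in $\Theta\,K(X)^kK(Y)^l$, where $\Theta\in R[[X,Y]]$ satisfies
\[
\Theta\equiv\sum_{m\ge1}X^{4m-2}(q_{4m+1}+q_{4m+2}Z)\pmod{Y^2}.
\]
\item[(2)] After setting $q_1=0$, $\Phi(E_{2k+1,2l})$ is the coefficient of $X^kY^l$ in $\Psi\,K(X)^kK(Y)^{l-1}$, where
\[
\Psi=\frac{c(X,Y)^2}{XZ^2}+\frac{c(X,Y)\,\sigma'(Y)}{YZ}.
\]
\end{enumerate}
\end{lemm}

\begin{proof}
Regard $w,x,y$ as indeterminates, and let $f(w,x,y)=p_*\prod_iQ(h+t_i)$ be given by \eqref{push} and \eqref{ts}. Put
\[
H=h^2,\quad D=\prod_{i=0}^3(H+t_i^2),\quad \sigma_i=\sigma(H+t_i^2),\quad b_i=t_i+\sigma_i.
\]
We write $\langle g\rangle$ for the coefficient of $H^{-1}$ in $g(H)/D$. It is unchanged when $H$ is translated in both $g$ and $D$, and $\langle1\rangle=0$. By \eqref{push}, $f$ is the coefficient of $h^{-1}$ in $\prod_i(h+b_i)/D$. Only the part which is odd in $h$ contributes, so
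\[
f=\Big\langle H\sum_ib_i+\sum_{i<j<m}b_ib_jb_m\Big\rangle.
\]
Since $D$ and the $\sigma_i$ involve only squares of the variables, we obtain
\begin{equation} \label{deriv}
\begin{aligned}
f_x&=\langle(b_0+b_2)(b_1+b_3)\rangle,& f_{wx}&=\langle b_1+b_3\rangle,\\
f_{xy}&=\langle\sigma_0+\sigma_1+\sigma_2+\sigma_3\rangle,\quad& f_{wxy}&=0.
\end{aligned}
\end{equation}
We shall apply Lemma~\ref{chain} to both factors of the base, noting that $w$ is the sum of their first Stiefel--Whitney classes. To evaluate the residues, observe that for power series $F,F_1$ in $X$, taking odd parts in $x$ gives
\begin{equation} \label{res}
\begin{aligned}
\Res\,Fe^{2k+1}&=[X^k]\,FK^k,\\
\Res\,(F+xF_1)U^{-1}e^{2l}&=[X^l]\,(F+\sigma(X)F_1)K^{l-1},
\end{aligned}
\end{equation}
where $[X^k]$ denotes the coefficient of $X^k$.

(1) Since $f_{wxy}=0$, Lemma~\ref{chain} shows that $\Phi(E_{2k+1,2l+1})$ is the residue in $x$ and $y$ of $\Theta\,e(x)^{2k+1}e(y)^{2l+1}$, where $\Theta=f_{xy}(x+y,x,y)$. At $w=x+y$ we have $\sigma_0=\sigma_3$, so
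\[
\Theta=\langle\sigma(H+X)+\sigma(H+Y)\rangle,\qquad D=(H+X)(H+Y)(H+Z)^2.
\]
This is a series in $X$ and $Y$, so \eqref{res} applies. Translate $H$ by $X$ in the first term and by $Y$ in the second. We find that $\Theta$ is linear in the $q_a$, and that the coefficient of $q_a$ is the part of degree $a-3$ in
\[
\frac1{1+Z}\Big(\frac1{(1+Y)^2}+\frac1{(1+X)^2}\Big)\equiv\frac{X^2(1+Z)}{1+X^4}\pmod{Y^2}.
\]
This proves (1).

(2) In the same way, $\Phi(E_{2k+1,2l})$ is the residue in $x$ and $y$ of
\[
\big(f_x+U(x)f_{wx}\big)(x,x,y)\;U(y)^{-1}e(x)^{2k+1}e(y)^{2l}.
\]
At $w=x$ we have $\sigma_0=\sigma_1$, and by \eqref{deriv} the first factor is
\[
\big\langle(y+\sigma_1+\sigma_2+\sigma(X))(y+\sigma_1+\sigma_3)\big\rangle.
\]
As $\langle1\rangle=0$, the effect of \eqref{res} is to replace the two explicit occurrences of $y$ by $\sigma(Y)$. After translating $H$ by $X$, we see that (2) holds with
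\[
\Psi=\big\langle\big(c(H,Z)+c(X,Y)\big)\,c(H,Y)\big\rangle,\qquad D=H^2(H+Y)(H+Z).
\]
Now $c(H,T)$ is divisible by $H(H+T)$. Hence $c(H,Z)c(H,Y)$ is divisible by $D$ and contributes nothing. The function $c(H,Y)/D$ has at most simple poles, at $H=Z$ and $H=0$. Its residues there are $c(X,Y)/(XZ^2)$ and $\sigma'(Y)/(YZ)$, the latter because $q_1=0$. This gives the stated value of $\Psi$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{nonb}]
{\it Case 1.} Suppose that $n$ is odd. The manifold $E_{2k+1,2l+1}$ has dimension $2k+2l+5$. Recall that $K(T)=1+q_1^2T+q_2^2T^3+\cdots$. For $m\ge1$, Lemma~\ref{genus}(1) shows that the monomial in the last column below has coefficient $1$ in $\Phi(E_{2k+1,2l+1})$. In the last two rows we use that $k$ is odd.
\[
\begin{array}{c|c|l}
n&(k,l)&\text{monomial}\\ \hline
8m+1&(4m-2,\,0)&q_{4m+1}\\
8m+3&(4m-1,\,0)&q_{4m+2}\\
8m+5&(4m-1,\,1)&q_{4m+1}q_1^4\\
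8m+7&(4m+1,\,0)&q_{4m+1}q_2^2
\end{array}
\]
This covers all odd $n\ge9$.

{\it Case 2.} Suppose that $n\ge14$ is even. Put $c_a=X^a+Y^a+Z^a$, which is non-zero exactly when $a$ is not a power of $2$. Let $a,b\ge2$ be distinct with $a+b=n/2+1$. The series $K$ and $c(X,Y)^2$ involve only squares of the $q_i$. So by Lemma~\ref{genus}(2), the coefficient of $q_aq_b$ in $\Phi(E_{2k+1,2l})$ is the coefficient of $X^kY^l$ in
\begin{equation} \label{mixed}
\frac{aY^{a-1}c_b+bY^{b-1}c_a}{YZ}.
\end{equation}
This polynomial is homogeneous of degree $n/2-2$, and $E_{2k+1,2l}$ has dimension $n$ when $k+l=n/2-2$. It suffices to choose $a,b$ so that \eqref{mixed} is non-zero.

If $n/2-2$ is not a power of $2$, take $a=3$ and $b=n/2-2\ge5$. Then $c_b$ is non-zero and symmetric, so its degree in $X$ is at least $3$, while that of $c_3$ is $2$. Hence \eqref{mixed} is non-zero. If $n/2-2$ is a power of $2$, it is at least $8$. Take $a=5$ and $b=n/2-4$, which is even and not a power of $2$. Then \eqref{mixed} equals $Y^3c_b/Z\ne0$.
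\end{proof}

\section{Bundles with fiber $\R P^2$} \label{sect:two}

We keep the base $B_d\times B_{d'}$ and the classes $x,y,w$. Let $F_{d,d'}$ be the $\R P^2$ bundle with $(t_0,t_1,t_2)=(0,x,y)$. We write $s_j$ for the characteristic class given by the $j$-th power sum of the Stiefel--Whitney roots. Recall from \cite{thom54} that, if $n+1$ is not a power of $2$, a closed $n$-manifold $M$ is a polynomial generator of the unoriented cobordism ring exactly when $s_n[M]=1$.

\begin{lemm} \label{two}
\begin{enumerate}
\item[(1)] If $n\ge2$ and $n+1$ is not a power of $2$, then $s_n[F_{d,d'}]=1$ for some $d,d'$ with $d+d'+2=n$.
\item[(2)] The $7$-manifold $F_{4,1}$ satisfies $w_1^2s_5[F_{4,1}]=1$.
\end{enumerate}
\end{lemm}

\begin{proof}
(1) The class $s_n$ of the base vanishes for dimensional reasons. Summing the three residues in \eqref{push}, we obtain
\[
p_*s_n=\frac{x^{n+1}+y^{n+1}+(x+y)^{n+1}}{xy(x+y)},
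\]
which is a non-zero polynomial of degree $n-2$. Choose a monomial $x^dy^{d'}$ occurring in it. On $B_d\times B_{d'}$ this monomial is the top class, and the others vanish since $x^{d+1}=y^{d'+1}=0$.

(2) Here $x^5=y^2=0$ and $s_5$ of the base vanishes. Therefore
\[
s_5=h^5+h^4x+hx^4+h^4y,\qquad w_1^2=w^2+x^2+h^2.
\]
By \eqref{push} we have $p_*h=0$ and $p_*h^m=x^{m-2}+x^{m-3}y$ for $m\ge3$. This gives $p_*s_5=x^2y$ and $p_*(h^2s_5)=0$, so $p_*(w_1^2s_5)=w^2x^2y+x^4y$. The second term is the top class. The first vanishes, because
\[
w^2x^2=(x_1x_2+x_2x_3)x_3x_4\quad\text{and}\quad x_2x_3^2=x_2^2x_3=x_1x_2x_3.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Stiefel--Whitney numbers are additive under disjoint union. Hence Theorem~\ref{real} and Lemma~\ref{two} give an arithmetic hyperbolic manifold with $s_n=1$ when $n+1$ is not a power of $2$, and one with $w_1^2s_5=1$ when $n=7$. The remaining dimensions $n=2^j-1\ge15$ are covered by Theorem~\ref{main1}.
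\end{proof}

\end{document}
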